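\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\ass}[2]{\vskip0.3cm\noindent{\bf #1}. {\sl #2}\vskip0.3cm\noindent}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\sG}{{\sf G}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\tr}{{\rm tr}\,}

\begin{document}

\title{The stabilised twisted trace formula and the automorphic dual of an arbitrary group: infinitesimal characters; isolation of cohomological representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\bigskip

{\bf Introduction}

Let $F$ be a number field, $v$ a real place of $F$ and $G$ a connected reductive group over $F$. Arthur's conjectures predict that only a small part of the unitary dual of $G(F_v)$ occurs in automorphic forms. For classical groups, the stabilisation of the twisted trace formula ([I], [III], [X], made unconditional by [HD]) gives a good approximation to this prediction, because it moves the question to $GL_n$. An exceptional group is not a twisted endoscopic group of any $GL_n$. We show that the same stabilisation nevertheless imposes a strong restriction on every group, with no local hypothesis.

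\ass{Theorem A}{There is an integer $N\geq1$, depending only on $\dim G_{SC}$, with the following property. Let $\pi$ be a unitary discrete automorphic representation of $G(\A_F)$ and let $\lambda$ be the infinitesimal character of $\pi_v$. Then there is a complex group $H$, dual to a connected reductive subgroup of maximal rank of $\hat G$, such that

(i) the restriction of $\lambda$ to $H_{SC}$ is the holomorphic part of the infinitesimal character of an irreducible unitary representation of $H_{SC}(\C)$;

(ii) the real part of $\lambda$ takes values in $\frac1N\Z$ on the central cocharacters of $H$.}

This is a real restriction because complex groups have far fewer complementary series than their real forms. We work out what it gives near the cohomological representations.

Let $\sG$ be the group of real points of a simply connected semisimple group over $\R$. Consider all triples $(F,v,G)$ for which $G\times_FF_v$ is this group. Let $\hat\sG_{aut}$ be the closure, in the unitary dual, of the union of the supports of the representations of $\sG$ on $L^2(G(F)\backslash G(\A_F))$. This set contains the automorphic dual, in the sense of [BLS] and [BS], of every rational form. Let $\lambda_0$ be the infinitesimal character of a finite-dimensional representation.

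\ass{Theorem B}{Every element of $\hat\sG_{aut}$ whose infinitesimal character is close enough to $\lambda_0$ is cohomologically induced, in the good range, from the product of a unitary character of a Levi subgroup $L$ and of spherical complementary series of some simple factors of $L$ that are locally isomorphic to $SL_2(\R)$ or $SL_2(\C)$.}

An irreducible unitary representation with infinitesimal character $\lambda_0$ is of the form $A_{\mathfrak q}(\chi)$, and we may assume that the Levi subgroup $L$ of $\mathfrak q$ has no compact simple factor. Consider the conditions

(a) the centre of $L$ is compact;

(b) no simple factor of $L$ is locally isomorphic to $SL_2(\R)$ or $SL_2(\C)$;

(c) no non-compact imaginary root $\beta$ orthogonal to the roots of $L$ satisfies $\langle\lambda_0,\check\beta\rangle=1$.

\ass{Theorem C}{If (a), (b) and (c) hold, then $A_{\mathfrak q}(\chi)$ is isolated in $\hat\sG_{aut}\cup\{A_{\mathfrak q}(\chi)\}$.}

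Vogan proved that $A_{\mathfrak q}(\chi)$ is isolated in the whole unitary dual if and only if (a) and (c) hold and $L$ has no factor $SO(m,1)$, $m\geq2$, or $SU(m,1)$, $m\geq1$ ([V2] theorem A.10). Theorem C thus removes the obstructions coming from $SO(m,1)$, $m\geq4$, and $SU(m,1)$, $m\geq2$, in every group. It gives uniform spectral gaps for differential forms. For instance, the congruence quotients of the Cayley hyperbolic plane have such a gap in every degree except possibly $7$, $8$ and $9$. In degrees $5$ and $6$ this cannot be deduced from unitarity.

The isolation problem is due to Bergeron, who explains in [B], section 3, the answer that Arthur's conjectures predict: condition (a) alone should suffice. For the trivial representation this is property $(\tau)$, whose proof Clozel completed in [C]. For orthogonal, unitary and symplectic groups, isolation theorems and spectral gaps were obtained by Bergeron and Clozel ([BC1], [BC2], [BC3]). The idea of bounding infinitesimal characters by transferring them to a group with a more rigid unitary dual is theirs. They transfer to a general linear group, and their results are stronger than ours where they apply. We know of no earlier result of this kind for non-trivial representations of the groups $F_4$, $E_6$, $E_7$, $E_8$.

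We do not prove the whole conjecture. The complementary series left in Theorem B are those that a failure of the Ramanujan conjecture would produce. To remove conditions (b) and (c) one would need an analogue of Selberg's $3/16$ theorem for exceptional groups, and our method does not provide one.

Here is the idea of the proof of Theorem A. Take $G$ quasi-split and simply connected, and let $E=F(\sqrt{-1})$. If $\pi$ had a base change to $E$, we could take $H=G$. The known proofs of base change for general groups assume conditions at auxiliary places that eliminate endoscopy, as in [L]. Without them one has only the two identities
$$(1)\qquad I^G=S^G+\sum_{{\bf G}'}i({\bf G}')S^{{\bf G}'},\qquad I^{\tilde H}=i\,S^G+\sum_{{\bf H}'}i({\bf H}')S^{{\bf H}'},$$
where $\tilde H$ is the base change space and the sums run over proper endoscopic data. The two sums are different, and the signs of their terms are unknown. We avoid comparing them. The set of infinitesimal characters allowed by Theorem A is built so as to contain the corresponding sets for all Levi subgroups and all endoscopic groups. At an infinitesimal character outside this set, both sums in (1) therefore vanish by induction. The first identity then says that $S^G$ is the character of a genuine representation. The second says that this character vanishes near the identity. So the representation is zero.

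The test functions in this argument are concentrated near a singular point and are cuspidal at no place. A simple trace formula would not suffice: we need the full stabilisation, including the singular weighted terms treated in [III].

Section 1 defines the allowed set and establishes its hereditary properties. Section 2 proves Theorem A. Section 3 is local and describes the unitary representations near $\lambda_0$, following Vogan. In section 4 we apply this description twice, to $\sG$ and to the complex groups of Theorem A, and obtain Theorems B and C and the spectral gaps.

\bigskip

\section{The sets $U_G(N)$}

\subsection{Definition}
The field $F$ and the real place $v$ are fixed in sections 1 and 2. Let $G$ be a connected reductive group over $F$. We write $(X,\Sigma,\check X,\check\Sigma)$ for its root datum, $W$ for its Weyl group, $G_{SC}$ for the simply connected cover of its derived group, and $\hat T$ for a maximal torus of $\hat G$. An infinitesimal character of $G(F_v)$ is a $W$-orbit in $X_\C=X\otimes\C$. Real parts and complex conjugates are taken with respect to $X\otimes\R$.

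Regard a complex semisimple group as a real Lie group. Its infinitesimal characters are pairs $(\lambda,\lambda')$, this pair being the one attached to the principal series induced from $z\mapsto z^\lambda\bar z^{\lambda'}$. We call $\lambda$ the holomorphic part. A unitary representation is its own Hermitian dual, so

(1) for an irreducible unitary representation, $\lambda'$ is conjugate to $-\bar\lambda$ under the Weyl group.

A subset $J\subset\Sigma$ is called a {\it subsystem} if $\check J$ is the set of roots of a connected reductive subgroup of $\hat G$ containing $\hat T$. Let $H_J$ be the simply connected complex group with root system $J$. For $\lambda\in X_\C$, let $\lambda_J$ be the restriction of $\lambda$ to the span of $\check J$.

Let $N\geq2$ be an even integer. We define $U_G(N)$ to be the set of $\lambda\in X_\C$ for which there is a subsystem $J$ such that

(2) $\lambda_J$ is the holomorphic part of the infinitesimal character of an irreducible unitary representation of $H_J$;

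(3) $N\langle\re\lambda,y\rangle\in\Z$ for every $y\in\check X$ orthogonal to $J$.

This set is stable under $W$ and depends only on the root datum. If $N$ divides $N'$, then $U_G(N)\subset U_G(N')$. Theorem A asserts that $\lambda\in U_G(N)$.

\subsection{Levi subgroups and isogenies}
For a Levi subgroup $M$ of $G$, we view the space ${\cal A}_M^*$ spanned over $\R$ by its rational characters as a subspace of $X\otimes\R$.

\ass{Lemma}{(i) For every Levi subgroup $M$, including $M=G$, we have $U_M(N)+i{\cal A}_M^*\subset U_G(N)$.

(ii) Let $\lambda$ be the infinitesimal character of an irreducible unitary representation of $G(F_v)$. Suppose that its restriction to $G_{SC}$ lies in $U_{G_{SC}}(N)$. Then $\lambda\in U_G(d!\,N)$, where $d=\dim G_{SC}$.}

Proof. A subsystem $J$ for $M$ is a subsystem for $G$. Adding an element of $i{\cal A}_M^*$ changes neither $\lambda_J$ nor $\re\lambda$. This gives (i).

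For (ii), let $\omega$ be the central character and let $y\in\check X$ be a central cocharacter. The character $z\mapsto\omega(y(z)\overline{y(z)})$ of $\C^\times$ is unitary and has the form $z^a\bar z^b$ with $a=\langle\lambda,y\rangle$. Hence $b=-\bar a$ and
$$(1)\qquad 2\langle\re\lambda,y\rangle=a-b\in\Z.$$
Take the subsystem $J$ provided by the hypothesis. Condition 1.1(2) is the same for $G$ and for $G_{SC}$. Let $y\in\check X$ be orthogonal to $J$. The exponent of the centre of $G_{SC}$ divides $d!$. So $d!\,y=y_1+y_2$, with $y_1$ in the coroot lattice and $y_2$ central. Then $y_1$ is orthogonal to $J$. Apply the hypothesis to $y_1$ and (1) to $y_2$. $\square$

\subsection{Endoscopic data}
Let ${\bf G}'=(G',{\cal G}',s)$ be an endoscopic datum of $G$, with $s\in\hat T$. The group $G'$ has the same lattice $X$, and its roots form a subsystem. Fix auxiliary data: an extension $G'_1$ of $G'$ by an induced central torus $C_1$, and an embedding $\hat\xi_1:{\cal G}'\to{}^LG'_1$. The lattice $X_1$ of $G'_1$ contains $X$, and $\check X_1\to\check X$ is surjective.

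Consider the subgroup $\C^\times$ of $W_{F_v}$. A continuous section $z\mapsto(g(z),z)$ of ${\cal G}'$ over $\C^\times$ has $g(z)$ in the centraliser of $s$. By connectedness, $g(z)\in\hat G'$. Thus $(1,z)\in{\cal G}'$, and
$$\hat\xi_1(1,z)=(z^\mu\bar z^{\mu'},z),$$
where $\mu,\mu'\in X_{1,\C}$ vanish on the coroots of $G'$ and $\mu-\mu'\in X_1$. As usual we choose the auxiliary data to be unitary. This is arranged by multiplying $\hat\xi_1$ by a central cocycle $w\mapsto|w|^a$. Then $\mu'=-\bar\mu$, so
$$(1)\qquad 2\,\re\mu\in X_1.$$
The infinitesimal characters of $G'_1(F_v)$ that transfer to $\lambda\in X_\C$ are those represented by $w\lambda+\mu$, with $w\in W$; see [I] 2.8. The sign of $\mu$ depends on conventions and plays no role.

\ass{Lemma}{If $\lambda+\mu\in U_{G'_1}(N)$, then $\lambda\in U_G(N)$.}

Proof. Let $J$ be a subsystem for $G'_1$ that satisfies 1.1(2) and 1.1(3) for $\lambda+\mu$. It is a subsystem for $G$, and $(\lambda+\mu)_J=\lambda_J$. Let $y\in\check X$ be orthogonal to $J$ and lift it to $y_1\in\check X_1$. Then $y_1$ is orthogonal to $J$, and
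$$\langle\re\lambda,y\rangle=\langle\re(\lambda+\mu),y_1\rangle-\langle\re\mu,y_1\rangle.$$
By (1), and since $N$ is even, this number lies in $\frac1N\Z$. $\square$

\bigskip

\section{Infinitesimal characters of automorphic representations}

\subsection{The stabilised formula}
Let $H$ be a connected reductive group over $F$. Let $\tilde H$ be either $H$ itself or the base change space of 2.2. Let $\nu$ be an infinitesimal character of $H(F_\infty)$. Let $V$ be a sufficiently large finite set of places. A function $f\in C_c^\infty(\tilde H(F_V))$, $K$-finite at infinity, is completed outside $V$ by the characteristic functions of hyperspecial subspaces. Write $I_\nu^{\tilde H}(f)$ for the $\nu$-component of the discrete part of the trace formula. The theorem of Moeglin and Waldspurger states that
$$(1)\qquad I_\nu^{\tilde H}(f)=\sum_{{\bf H}'}i(\tilde H,{\bf H}')\sum_{\nu'\mapsto\nu}S_{\nu'}^{{\bf H}'}(f^{{\bf H}'}).$$
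This is formula (2) in the introduction of [X], summed over the Hecke characters outside $V$. The untwisted case is due to Arthur [A]. The weighted fundamental lemmas on which both depend are proved in [HD]. The outer sum is finite. It runs over the relevant elliptic endoscopic data unramified outside $V$, and its coefficients are positive. We use the following properties, which are part of the definitions and of the theorem.

(2) The distribution $I_\nu^{\tilde H}$ is a linear combination of twisted characters of irreducible representations with infinitesimal character $\nu$. Each of these is a constituent of a representation unitarily induced from the discrete spectrum of a Levi subgroup $M$. If $\tilde H=H$, the contribution of $M=H$ is a positive multiple of $\tr R_\nu^H(f)$, where $R_\nu^H$ is the $\nu$-part of the discrete spectrum.

(3) For quasi-split $H$, there is a stable distribution $S_\nu^H$. The term $S_{\nu'}^{{\bf H}'}$ in (1) is the component of $S_{\nu'}^{H'_1}$ that transforms by the appropriate character of $C_1$.

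(4) If $\tilde H=H$, exactly one datum in (1) has $\dim H'_{SC}=\dim H_{SC}$. Its group is the quasi-split inner form $H^*$.

Two conventions can be ignored. When the centre of $H$ is isotropic, representations are taken up to twisting by $i{\cal A}_H^*$; this is harmless by lemma 1.2(i). Also, (1) is stated for $K$-spaces, which are finite unions of twisted spaces; we use functions supported on the component $\tilde H$.

\subsection{The base change space}
In this subsection and the next, $G$ is quasi-split, semisimple and simply connected. Let $E=F(\sqrt{-1})$, so that $E_v=\C$. Let $H=Res_{E/F}(G_E)$, let $\sigma$ be the involution of $H$ defined by the Galois group, and put $\tilde H=H\sigma$. Then $\hat H=\hat G\times\hat G$, the dual involution $\hat\sigma$ exchanges the factors, and $Z(\hat H)=\{1\}$.

Let ${\bf H}'=(H',{\cal H}',\tilde s)$ be an endoscopic datum of $\tilde H$. After conjugation, $\tilde s=(s,1)\hat\sigma$ with $s\in\hat T$. The centraliser of $\tilde s$ in $\hat H$ is $Z_{\hat G}(s)$, embedded diagonally. Since $\sigma$ preserves a pinning defined over $F$, the endoscopic space is the group $H'$ itself; compare [III] 6.3. We take the auxiliary space to be the group $H'_1$.

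The discussion of 1.3, including its lemma, applies unchanged to the inclusion $\hat H'=Z_{\hat G}(s)^0\subset\hat G$. An infinitesimal character $\lambda+\mu$ of $H'_1(F_v)$ transfers to an infinitesimal character of $H(F_v)=G(\C)$ with holomorphic part $\lambda$.

If $s\neq1$, then $s$ is not central, so $\dim H'_{SC}<\dim G$. If $s=1$, then ${\cal H}'$ is the centraliser of $\hat\sigma$ in ${}^LH$, which is ${}^LG$. There is therefore exactly one datum of this kind. We call it principal. Its group is $G$ and it needs no auxiliary data. An element $\gamma\in G$ corresponds to $\delta\in\tilde H$ when $\gamma$ and $\delta^2$ are conjugate over the algebraic closure. The transfer factor is constant ([KS], [L]). We write $\tilde f^G$ for the transfer of $\tilde f$ to the principal datum.

\subsection{Transfer near the identity}
The following lemma is standard; see [L], chapter 3. We include the proof.

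\ass{Lemma}{Let $u$ be any place of $F$. There is a neighbourhood ${\cal V}_u$ of $1$ in $G(F_u)$ such that every $f\in C_c^\infty({\cal V}_u)$ is a transfer $\tilde f^G$ of some $\tilde f\in C_c^\infty(\tilde H(F_u))$.}

Proof. Let $\mathfrak v$ be the set of $Z\in\mathfrak g(F_u)$ for which all eigenvalues of $ad(Z)$ have absolute value less than a small $\epsilon$. The map $Z\mapsto\exp(2Z)$ is equivariant. It is injective on $\mathfrak v$ and on the analogous set over any finite extension. Its image ${\cal V}_u$ is open. Consider the map
$$(1)\qquad H(F_u)\times\mathfrak v\to\tilde H(F_u),\qquad(g,Z)\mapsto g^{-1}\exp(Z)\sigma g.$$
It is a submersion, since $1+e^{ad(Z)}$ is invertible on the $(-1)$-eigenspace of $\sigma$. Suppose that $g^{-1}\exp(Z)\sigma g=\exp(Z')\sigma$. Squaring gives $Ad(g)^{-1}Z=Z'$. It follows that $g$ commutes with $\sigma$, that is, $g\in G(F_u)$. So the fibres of (1) are the orbits of $G(F_u)$.

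Choose $\alpha\in C_c^\infty(H(F_u))$ with integral $1$. Define $\tilde f$ to be zero outside the image of (1), and put
$$\tilde f(g^{-1}\exp(Z)\sigma g)=\int_{G(F_u)}\alpha(hg)\,f(h\exp(2Z)h^{-1})\,dh.$$
This function is smooth and compactly supported. For regular semisimple $Z$, its orbital integral at $\exp(Z)\sigma$ equals that of $f$ at $\exp(2Z)$. The Weyl discriminants at these two points differ by a constant factor.

Let $\gamma\in G(F_u)$ be strongly regular. By the description of the fibres, the classes in the image of (1) that correspond to $\gamma$ are in bijection with the conjugacy classes in ${\cal V}_u$ that are stably conjugate to $\gamma$. Hence a constant multiple of $\tilde f$ has transfer $f$. $\square$

\subsection{The induction}
For a group $G$ and an even integer $N$, consider the assertion

$P(G,N)$: for every $\nu$ with $\nu_v\notin U_G(N)$, we have $R_\nu^G=0$; if $G$ is quasi-split, we also have $S_\nu^G=0$.

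It implies $P(G,N')$ when $N$ divides $N'$. For a torus, $P(G,2)$ holds by 1.2(1). Let $d\geq1$. In this subsection we assume that $P(H,N)$ holds for every $H$ over $F$ with $\dim H_{SC}<d$.

\ass{Lemma}{Let $G$ be a group with $\dim G_{SC}=d$, and suppose that $\nu_v\notin U_G(N)$. There is $c>0$ such that $\tr R_\nu^G(f)=c\,S_\nu^{G^*}(f^{G^*})$ for all $f$.}

Proof. Apply 2.1(1) to $G$. On the left, the terms attached to proper Levi subgroups vanish by the induction hypothesis and lemma 1.2(i). On the right, the terms attached to data other than $G^*$ vanish by the induction hypothesis and lemma 1.3. $\square$

\ass{Proposition}{Let $G$ be quasi-split, semisimple and simply connected, of dimension $d$. If $\nu_v\notin U_G(N)$, then $R_\nu^G=0$.}

Proof. Suppose that $R_\nu^G\neq0$. Choose $V$ large enough for the trace formulas of $G$ and of the space $\tilde H$ of 2.2, and large enough that $R_\nu^G$ has a non-zero vector unramified outside $V$. Let $\tilde\nu$ be the transfer of $\nu$ by the principal datum. No other infinitesimal character of $G(F_\infty)$ has this transfer. We apply 2.1(1) to $\tilde H$ and $\tilde\nu$.

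The holomorphic part of $\tilde\nu_v$ is $\nu_v$. If a unitary representation of $G(\C)$ had infinitesimal character $\tilde\nu_v$, then $\nu_v$ would lie in $U_G(N)$, with $J=\Sigma$. So there is no such representation, and $I_{\tilde\nu}^{\tilde H}=0$ by 2.1(2).

Let ${\bf H}'$ be a non-principal datum and let $\nu'\mapsto\tilde\nu$. Then $\nu'_v=w\nu_v+\mu$ for some $w\in W$. By lemma 1.3, $\nu'_v\notin U_{H'_1}(N)$. Since $\dim H'_{SC}<d$, we get $S_{\nu'}^{{\bf H}'}=0$.

Only the principal term remains, and it must be zero. By the lemma above, $\tr R_\nu^G$ is a positive multiple of $S_\nu^G$. In particular it is stable, and
$$(1)\qquad\tr R_\nu^G(\tilde f^G)=0$$
for every $\tilde f\in C_c^\infty(\tilde H(F_V))$ that is $K$-finite at infinity.

We may drop the $K$-finiteness. Indeed, fix the non-archimedean components of $\tilde f$. By Harish-Chandra's finiteness theorem, $\tr R_\nu^G$ becomes a finite stable combination of characters of $G(F_\infty)$. It is given by a function that is locally bounded after multiplication by the square root of the Weyl discriminant. The Weyl integration formula then shows that the left side of (1) is a distribution in $\tilde f_\infty$. The $K$-finite functions are dense, so (1) holds for all $\tilde f$.

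Now take $\phi\in C_c^\infty(G(F_V))$ non-negative, with integral $1$ and with very small support around $1$. Then $R_\nu^G(\phi)\neq0$. We may take $\phi$ to be a product of local functions, with $f=\phi*\phi^*$ supported in $\prod_{u\in V}{\cal V}_u$. By lemma 2.3, $f$ is a transfer. But $\tr R_\nu^G(f)$ is the square of the Hilbert--Schmidt norm of $R_\nu^G(\phi)$, which is positive. This contradicts (1). $\square$

\subsection{Proof of Theorem A}
We keep the induction hypothesis of 2.4 and prove $P(G,d!\,N)$ for every $G$ with $\dim G_{SC}=d$. The integers produced in this way depend only on $d$, so the theorem will follow. Let $\nu$ satisfy $\nu_v\notin U_G(d!\,N)$. In particular $\nu_v\notin U_G(N)$.

Suppose first that $G$ is quasi-split. Assume that there is a non-zero automorphic form $\varphi$ in $R_\nu^G$. By real approximation, $G(F)$ meets every component of $G(F_\infty)$. So, after translating $\varphi$ by a finite adele, we may assume that its pull-back to $G_{SC}(\A_F)$ is non-zero. This pull-back is an automorphic form whose constant terms are the pull-backs of those of $\varphi$. It is square-integrable by Langlands' criterion on exponents ([MW] I.4.11). By proposition 2.4, the restriction of $\nu_v$ to $G_{SC}$ lies in $U_{G_{SC}}(N)$. Lemma 1.2(ii) gives $\nu_v\in U_G(d!\,N)$, a contradiction. Hence $R_\nu^G=0$, and lemma 2.4 gives $S_\nu^G=0$.

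For general $G$, we have just seen that $S_\nu^{G^*}=0$. Lemma 2.4 gives $\tr R_\nu^G(f)=0$ for all large $V$ and all $f$. Hence $R_\nu^G=0$. $\square$

\ass{Corollary}{Let $\sG$ be as in the introduction. There is an even integer $N$ such that the infinitesimal character of every element of $\hat\sG_{aut}$ lies in the closure of $U_\sG(N)$.}

Proof. Take an integer $N$ that works in Theorem A for all dimensions at most $\dim\sG$. By Langlands' theorem [MW], $L^2(G(F)\backslash G(\A_F))$ is a direct integral of representations unitarily induced from the discrete spectra of Levi subgroups. Their infinitesimal characters at $v$ lie in $U_\sG(N)$, by Theorem A and lemma 1.2(i). This set does not depend on $(F,v,G)$. Finally, the infinitesimal character is a continuous function on the unitary dual. $\square$

\bigskip

\section{Unitary representations near a regular integral infinitesimal character}

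\subsection{Review of cohomological induction}
Let $\sG$ be the group of real points of a simply connected semisimple group. It is connected, and it may be a complex group. Fix a Cartan involution $\theta$, with fixed group $K$ and complexified decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Let $\lambda_0$ be dominant, regular and integral. An infinitesimal character close to $\lambda_0$ has a unique representative close to $\lambda_0$, and we always use that one.

Let $\mathfrak q=\mathfrak l\oplus\mathfrak u$ be a $\theta$-stable parabolic subalgebra. Its normaliser $L$ in $\sG$ is connected. Let ${\cal R}_{\mathfrak q}$ be cohomological induction in degree $\dim(\mathfrak u\cap\mathfrak k)$. It takes infinitesimal character $\lambda-\rho(\mathfrak u)$ to $\lambda$. The good range is the open set where $\re\langle\lambda,\check\alpha\rangle>0$ for all roots $\alpha$ of $\mathfrak u$. We need three known results.

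(1) In the good range, ${\cal R}_{\mathfrak q}$ is exact, can be computed in stages, and takes irreducible modules to irreducible modules. An irreducible module $Y$ is unitary if and only if ${\cal R}_{\mathfrak q}(Y)$ is unitary ([KV], [V1] theorem 1.3).

(2) In the good range, ${\cal R}_{\mathfrak q}$ takes a standard character of $L$ to a standard character of $\sG$. The Cartan subgroup and the continuous parameter are unchanged, and the discrete parameter is shifted by a fixed amount. The constituents containing lowest $K$-types correspond to each other ([SV], [KV]; see the summary in [B], section 1).

(3) An irreducible unitary representation with infinitesimal character $\lambda_0$ has the form $A_{\mathfrak q}(\chi)={\cal R}_{\mathfrak q}(\chi)$, where $\chi$ is a unitary character of $L$ in the good range [S]. Replacing the compact simple factors of $L$ by maximal tori does not change the representation. Once this is done, $(\mathfrak q,\chi)$ is unique up to conjugation by $K$ ([VZ], [V2]).

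\subsection{Convergent sequences}
Given $\mathfrak q$, let $L=(L\cap K)AN$ be an Iwasawa decomposition, and let $\rho\in\mathfrak a^*$ be the half-sum of the positive restricted roots. For $\xi\in\mathfrak a^*$, let $J_L(\xi)$ be the irreducible spherical representation of $L$ with parameter $\xi$. Thus $J_L(\rho)$ is trivial.

Let $L_1,\dots,L_r$ be the simple factors of $L$ of real rank one, and let $\rho_j$ be the component of $\rho$ in $L_j$. Choose a $\theta$-stable Cartan subalgebra of $\mathfrak l$ containing $\mathfrak a$, and extend elements of $\mathfrak a^*$ by zero on its compact part. Choose positive roots that include those of $\mathfrak u$ and those of $N$.

The following lemma is the method of [V2].

\ass{Lemma}{Let $(\pi_n)$ be a sequence of irreducible unitary representations of $\sG$ whose infinitesimal characters $\lambda_n$ tend to $\lambda_0$. After passing to a subsequence, there are $\mathfrak q$ and $\chi$ as in 3.1(3) such that
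$$(1)\qquad\pi_n={\cal R}_{\mathfrak q}(J_L(\xi_n)\otimes\chi),\qquad\xi_n=\rho+i\zeta_n-\sum_{j=1}^rt_{n,j}\rho_j.$$
Here $\zeta_n$ is real and vanishes on $[\mathfrak l,\mathfrak l]$, the $t_{n,j}$ are real and non-negative, and all these terms tend to $0$. Moreover
$$(2)\qquad\re\lambda_n-\lambda_0=-\sum_{j=1}^rt_{n,j}\rho_j.$$}

Proof. By the Langlands--Vogan classification, $\pi_n$ is the constituent of a representation $Ind_{P_n}^\sG(\delta_n\otimes e^{\xi_n})$ that contains a certain lowest $K$-type $\tau_n$. Here $P_n$ is a cuspidal parabolic subgroup and $\delta_n$ is in the discrete series. Since $\lambda_n$ is bounded, we may assume that $(P_n,\delta_n,\tau_n)=(P,\delta,\tau)$ is constant and that $\xi_n$ has a limit $\xi$.

Let $\pi_\infty$ be the constituent of $Ind_P^\sG(\delta\otimes e^\xi)$ containing $\tau$. This $K$-type has multiplicity one in the induced representations. So the $\tau$-spherical function of $\pi_\infty$ is the limit of those of the $\pi_n$, and $\pi_\infty$ is unitary. By 3.1(3), $\pi_\infty={\cal R}_{\mathfrak q}(J_L(\rho)\otimes\chi)$ for some $\mathfrak q$ and $\chi$.

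By 3.1(2) and the uniqueness of Langlands data, we may conjugate so that the split component of $P$ is $A$, $\xi=\rho$, and $\delta$ corresponds to the spherical principal series of $L$ twisted by $\chi$. For large $n$, the module $J_L(\xi_n)\otimes\chi$ is in the good range. Applying 3.1(2) again gives $\pi_n={\cal R}_{\mathfrak q}(J_L(\xi_n)\otimes\chi)$. By 3.1(1), $J_L(\xi_n)$ is unitary. It tends to the trivial representation.

We now examine $\xi_n$ on each factor of $L$. On the centre it is imaginary. On a simple factor of real rank at least two, $J_L(\xi_n)$ is trivial for large $n$, by Kazhdan's property (T). On a factor $L_j$ of real rank one, a unitary spherical parameter close to $\rho_j$ has the form $(1-t)\rho_j$ with $t\geq0$. This proves (1). Since $\lambda_n-\lambda_0=\xi_n-\rho$, we get (2). $\square$

For a real linear combination $x$ of roots, let $supp(x)$ be the set of simple roots whose coefficient in $x$ is non-zero. The simple roots of $\mathfrak l$ are simple roots of $\mathfrak g$. We have

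(3) $supp(\rho_j)$ is the set of all simple roots of the complexified Lie algebra of $L_j$.

Indeed, on each simple factor of that Lie algebra, $\rho_j$ is dominant and non-zero. The inverse of an indecomposable Cartan matrix has strictly positive entries, and (3) follows.

\subsection{The set $U_\sG(N)$ near $\lambda_0$}

\ass{Proposition}{There is an open neighbourhood ${\cal U}$ of $\lambda_0$ with the following property. If $\lambda\in{\cal U}$ lies in the closure of $U_\sG(N)$, then the elements of $supp(\re\lambda-\lambda_0)$ are pairwise orthogonal.}

Proof. The conclusion says that $\re\lambda-\lambda_0$ lies in a certain finite union of subspaces. This is a closed condition, so it is enough to treat $\lambda\in U_\sG(N)$. Suppose that a sequence $\lambda_n\in U_\sG(N)$ tends to $\lambda_0$ and that no term satisfies the conclusion. We may assume that the same subsystem $J$ serves in 1.1(2) and 1.1(3) for all $n$. By 1.1(3),

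(1) for large $n$, $\re\lambda_n-\lambda_0$ vanishes on every $y\in\check X$ orthogonal to $J$.

Choose irreducible unitary representations $\Pi_n$ of $H_J$ as in 1.1(2). By 1.1(1), their infinitesimal characters tend to $(\lambda_{0,J},-\lambda_{0,J})$, which is regular and integral. Apply lemma 3.2 to the real group $H_J$.

The resulting group $L$ is the centraliser of a compact torus in a complex group, so it is itself a complex group. Its simple factors of real rank one are therefore locally isomorphic to $SL_2(\C)$. Let $\alpha_1,\dots,\alpha_r\in J$ be their positive roots on the holomorphic side. These roots are pairwise orthogonal. Since $\chi$ is trivial on these factors, $\langle\lambda_0,\check\alpha_j\rangle=1$. The holomorphic part of 3.2(2) says that
$$(2)\qquad\re\lambda_n-\lambda_0=-\frac12\sum_{j=1}^rt_{n,j}\alpha_j$$
on the span of $\check J$. Both sides vanish on the orthogonal of $J$, by (1). So (2) holds in $X\otimes\R$.

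Now $\lambda_0$ is dominant, regular and integral for the whole root system $\Sigma$. A coroot on which it takes the value $1$ is therefore simple. Thus the $\alpha_j$ are pairwise orthogonal simple roots of $\Sigma$, and (2) contradicts the choice of the $\lambda_n$. $\square$

\bigskip

\section{The automorphic dual near cohomological representations}

\subsection{Proof of Theorem B}

\ass{Proposition}{In lemma 3.2, suppose that the $\pi_n$ belong to $\hat\sG_{aut}$. Then, for large $n$, we have $t_{n,j}=0$ unless $L_j$ is locally isomorphic to $SL_2(\R)$ or $SL_2(\C)$.}

Proof. By corollary 2.5 and proposition 3.3, the elements of $supp(\re\lambda_n-\lambda_0)$ are pairwise orthogonal for large $n$. Suppose that $t_{n,j}\neq0$. The sets $supp(\rho_i)$ are disjoint. So, by 3.2(2) and 3.2(3), $supp(\re\lambda_n-\lambda_0)$ contains all the simple roots of the complexified Lie algebra of $L_j$. The Dynkin diagram of this algebra thus has no edge. Hence $L_j$ is locally $SL_2(\R)$ or $SL_2(\C)$. $\square$

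If Theorem B were false, there would be a sequence of counterexamples with infinitesimal characters tending to $\lambda_0$. Lemma 3.2 and the proposition show that infinitely many of its terms have the required form. This proves the theorem.

\subsection{Proof of Theorem C}
Let $\pi$ be irreducible and unitary, with infinitesimal character $\lambda_0$. Suppose that $\pi$ is a limit of a sequence $\pi_n\in\hat\sG_{aut}$ with $\pi_n\neq\pi$. We show that one of (a), (b), (c) fails for $\pi$.

The infinitesimal characters of the $\pi_n$ tend to $\lambda_0$. So we may assume that they are given by 3.2(1), and that the set $S$ of indices $j$ with $t_{n,j}\neq0$ does not depend on $n$. By proposition 4.1, $L_j$ is locally $SL_2(\R)$ or $SL_2(\C)$ for $j\in S$. Write $I_j(t)$ for the full spherical principal series of $L_j$ with parameter $(1-t)\rho_j$. It is irreducible for $0<t<1$. Therefore $\pi_n={\cal R}_{\mathfrak q}(Y_n)$, where
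$$Y_n=\chi\,e^{i\zeta_n}\otimes\bigotimes_{j\in S}I_j(t_{n,j}).$$
Put $Y=\chi\otimes\bigotimes_{j\in S}I_j(0)$. Let us show that

(1) $\pi$ is a constituent of ${\cal R}_{\mathfrak q}(Y)$.

The module $Y_n$ is induced from a one-dimensional representation of a fixed parabolic subgroup of $L$. Its character is a fixed finite combination of standard characters in which only the continuous parameters vary. By 3.1(2), the character of $\pi_n$ tends to that of ${\cal R}_{\mathfrak q}(Y)$. If (1) failed, we could find $\phi\in C_c^\infty(\sG)$ that acts by zero on every constituent of ${\cal R}_{\mathfrak q}(Y)$ and satisfies $\pi(\phi)\neq0$. The trace of a positive element is lower semicontinuous on the unitary dual ([D] 3.5.9). We would get
$$0<\tr\pi(\phi*\phi^*)\leq\liminf_n\,\tr\pi_n(\phi*\phi^*)=0.$$
This proves (1).

The constituents of $I_j(0)$ are the trivial representation and the representations $A_{\mathfrak b}(1)$, where $\mathfrak b$ is a $\theta$-stable Borel subalgebra for $L_j$. By (1) and induction in stages, $\pi=A_{\mathfrak q'}(\chi')$ for some $\mathfrak q'\subset\mathfrak q$. The Levi subgroup $L'$ is obtained from $L$ by replacing the factors $L_j$, for $j$ in some subset $S'\subset S$, by fundamental Cartan subgroups. We also replace the compact simple factors by maximal tori. By 3.1(3), $L'$ is then the group to which conditions (a), (b), (c) refer. There are four cases.

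If $S=\emptyset$, then $\pi={\cal R}_{\mathfrak q}(\chi)$. Since $\pi_n\neq\pi$, we have $\zeta_n\neq0$. So the centre of $L$ is not compact, and neither is that of $L'$. Condition (a) fails.

If there is $j\in S\setminus S'$, then $L_j$ is a factor of $L'$. Condition (b) fails.

If there is $j\in S'$ with $L_j$ locally $SL_2(\C)$, then the centre of $L'$ contains a Cartan subgroup of $L_j$, which is not compact. Condition (a) fails.

If there is $j\in S'$ with $L_j$ locally $SL_2(\R)$, let $\beta$ be the root of $L_j$ that occurs in $\mathfrak q'$. It is imaginary and non-compact, it is orthogonal to the roots of $L'$, and $\langle\lambda_0,\check\beta\rangle=1$. Condition (c) fails. $\square$

\subsection{Spectral gap for differential forms}
By a congruence lattice of $\sG$ we mean a congruence subgroup of $G(F)$, for a triple $(F,v,G)$ as in the introduction such that $G$ is compact at the other archimedean places. Let ${\cal E}$ be an irreducible finite-dimensional representation of $\sG$, with an admissible inner product, and let $k\geq0$.

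\ass{Proposition}{Suppose that (a), (b), (c) hold for every irreducible unitary $\pi$ with $H^k(\mathfrak g,K;\pi\otimes{\cal E})\neq0$. Then there is $\epsilon>0$ such that, for every torsion-free congruence lattice $\Gamma$ of $\sG$, the Laplacian on square-integrable ${\cal E}$-valued $k$-forms on $\Gamma\backslash\sG/K$ has no spectrum in the open interval $(0,\epsilon)$.}

Proof. Write $c_\pi$ and $c_{\cal E}$ for the eigenvalues of the Casimir element $\Omega$. Suppose that no such $\epsilon$ exists. By Kuga's lemma ([BW] II.2), there are a $K$-type $\tau$ of $\wedge^k\mathfrak p\otimes{\cal E}^*$ and a sequence $\pi_n\in\hat\sG_{aut}$ containing $\tau$, with $0<c_{\cal E}-c_{\pi_n}\to0$.

Let $\varphi_n$ be the diagonal matrix coefficient of a unit vector of type $\tau$ in $\pi_n$. These functions are bounded by $1$. They are eigenfunctions, with bounded eigenvalues, of the elliptic operator $\Omega-2\Omega_K$. So a subsequence converges locally uniformly, with all derivatives, to a function $\varphi$. This limit is positive definite, of type $\tau$, an eigenfunction of the centre of the enveloping algebra, and $\varphi(1)=1$. It generates a unitary representation of finite length.

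Let $\pi$ be an irreducible summand of this representation that contains $\tau$. Then $c_\pi=c_{\cal E}$, so $H^k(\mathfrak g,K;\pi\otimes{\cal E})\neq0$ ([BW] II.3). Moreover $\pi$ lies in the closure of the set of the $\pi_n$ and is different from each of them. This contradicts Theorem C. $\square$

\subsection{The Cayley hyperbolic plane}
Take for $\sG$ the form of $F_4$ of real rank one. The symmetric space has dimension $16$.

\ass{Corollary}{The conclusion of proposition 4.3 holds for every ${\cal E}$ and every $k\notin\{7,8,9\}$.}

Proof. The group $\sG$ has a compact Cartan subgroup. So (a) always holds, and no $L$ has a factor $SL_2(\C)$. The cohomology of $A_{\mathfrak q}(\chi)$ lies in degrees between $8-m$ and $8+m$, where $2m=\dim(\mathfrak l\cap\mathfrak p)$ [VZ]. Since the real rank is one, a Levi subgroup has at most one non-compact simple factor.

If (b) fails, this factor is locally $SL_2(\R)$, and $m=1$. If (c) fails, the root $\beta$ is simple, and adjoining it to $\mathfrak l$ gives a Levi subalgebra with one more non-compact simple factor. So $L$ is compact and $m=0$. In both cases the cohomology lies in degrees $7$, $8$, $9$. $\square$

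{\bf Remark.} For trivial coefficients, the representation attached to $L=Spin(6,1)\cdot SO(2)$ has cohomology in degree $5$. It is the end of a complementary series of $\sG$, induced from that of $Spin(6,1)$, which carries forms of degrees $5$ and $6$ with arbitrarily small eigenvalues. So unitarity alone cannot give the corollary in these degrees.

\bigskip

{\bf Bibliography}

[A] J. Arthur: {\it A stable trace formula III. Proof of the main theorems}, Ann. of Math. 158 (2003)

[B] N. Bergeron: {\it Repr\'esentations cohomologiques isol\'ees, applications cohomologiques}, arXiv:math/0511689

[BC1] N. Bergeron, L. Clozel: {\it Spectre automorphe des vari\'et\'es hyperboliques et applications topologiques}, Ast\'erisque 303 (2005)

[BC2] ---------: {\it Quelques cons\'equences des travaux d'Arthur pour le spectre et la topologie des vari\'et\'es hyperboliques}, Invent. Math. 192 (2013)

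[BC3] ---------: {\it Sur le spectre et la topologie des vari\'et\'es hyperboliques de congruence: les cas complexe et quaternionien}, arXiv:1406.3765

[BLS] M. Burger, J.-S. Li, P. Sarnak: {\it Ramanujan duals and automorphic spectrum}, Bull. Amer. Math. Soc. 26 (1992)

[BS] M. Burger, P. Sarnak: {\it Ramanujan duals II}, Invent. Math. 106 (1991)

[BW] A. Borel, N. Wallach: {\it Continuous cohomology, discrete subgroups, and representations of reductive groups}, second edition, Amer. Math. Soc. 2000

[C] L. Clozel: {\it D\'emonstration de la conjecture $\tau$}, Invent. Math. 151 (2003)

[D] J. Dixmier: {\it $C^*$-algebras}, North-Holland 1977

[HD] C. Halleck-Dub\'e: {\it The weighted fundamental lemma for non-split groups}, arXiv:2611.26750

[KS] R. Kottwitz, D. Shelstad: {\it Foundations of twisted endoscopy}, Ast\'erisque 255 (1999)

[KV] A. Knapp, D. Vogan: {\it Cohomological induction and unitary representations}, Princeton Univ. Press 1995

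[L] J.-P. Labesse: {\it Cohomologie, stabilisation et changement de base}, Ast\'erisque 257 (1999)

[MW] C. Moeglin, J.-L. Waldspurger: {\it Spectral decomposition and Eisenstein series}, Cambridge Univ. Press 1995

[S] S. Salamanca-Riba: {\it On the unitary dual of real reductive Lie groups and the $A_{\mathfrak q}(\lambda)$ modules: the strongly regular case}, Duke Math. J. 96 (1999)

[SV] B. Speh, D. Vogan: {\it Reducibility of generalized principal series representations}, Acta Math. 145 (1980)

[V1] D. Vogan: {\it Unitarizability of certain series of representations}, Ann. of Math. 120 (1984)

[V2] ---------: {\it Isolated unitary representations}, in Automorphic forms and applications, IAS/Park City Math. Ser. 12 (2007)

[VZ] D. Vogan, G. Zuckerman: {\it Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984)

[I] J.-L. Waldspurger: {\it Stabilisation de la formule des traces tordue I: endoscopie tordue sur un corps local}, preprint 2014

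[III] ---------: {\it Stabilisation de la formule des traces tordue III: int\'egrales orbitales et endoscopie sur un corps local non-archim\'edien; r\'eductions et preuves}, preprint 2014

[X] C. Moeglin, J.-L. Waldspurger: {\it Stabilisation de la formule des traces tordue X: stabilisation spectrale}, arXiv:1412.2981

\end{document}
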